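\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Binormal curvature flow with variable tension]{A derivation of the binormal curvature flow with variable tension from the Gross--Pitaevskii equation with arbitrary data of logarithmic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gross--Pitaevskii equation, vortex filaments, binormal curvature flow, stress tensor, ill-prepared data, tangent measures}
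\subjclass[2020]{35Q55, 35Q56, 49Q15, 76B47}

\begin{abstract}
In this paper, we will pass to the small-core limit in the three-dimensional Gross--Pitaevskii equation, for all times, assuming only that the energy is $O(|\log\eps|)$. The data need not be well prepared, and the vortex filaments may be non-smooth, carry multiplicity, or reconnect. We show that the limiting vorticity solves a weak form of the binormal curvature flow, in which the curvature is multiplied by a scalar tension and all remaining stress is singular with respect to the vorticity. Both corrections are bounded linearly by the energy in excess of the length. The main step is a rigidity theorem: the dynamics forces the limiting stress tensor to be symmetric about the tangent at almost every point of the vortex set, however large the excess energy is.

We will then show that a smooth limiting filament, near which little energy accumulates, follows the binormal flow up to a time-dependent factor in its speed. This factor cannot be removed. We construct solutions whose vorticity converges to a unit ring travelling at any prescribed speed in $(-\infty,1)$.
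\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup of the problem}

Let $\Lambda$ be either $\R^3$ or $\T^3=(\R/2\pi\Z)^3$. We will study the vortex lines of the \emph{Gross--Pitaevskii equation}
\begin{equation}\label{GP}
i|\log\eps|\,\partial_t u_\eps+\Delta u_\eps+\frac{1}{\eps^2}(1-|u_\eps|^2)u_\eps=0\quad\text{on }\R\times\Lambda
\end{equation}
as the core radius $\eps$ tends to zero. The factor $|\log\eps|$ selects the time scale on which a curved vortex moves with speed of order one. The normalized \emph{energy density}, \emph{vorticity} and \emph{stress} are
\begin{equation}\label{quantities}
\begin{gathered}
e_\eps:=\frac{1}{\pi|\log\eps|}\Big(\frac{|\nabla u_\eps|^2}{2}+\frac{(1-|u_\eps|^2)^2}{4\eps^2}\Big),\\
\omega_\eps:=\frac{1}{2\pi}\curl\operatorname{Im}(\bar u_\eps\nabla u_\eps),\qquad
S_\eps:=\frac{\operatorname{Re}(\nabla\bar u_\eps\otimes\nabla u_\eps)}{\pi|\log\eps|}.
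\end{gathered}
\end{equation}
The energy $E_\eps:=\int_\Lambda e_\eps\,dx$ is conserved. Our only standing assumption is
\begin{equation}\label{energy}
\sup_\eps E_\eps<\infty.
\end{equation}

Consider a vortex of degree one and of minimal energy along a closed curve $\Gamma$ with unit tangent $\tau$. The three quantities in \eqref{quantities} are then close to the length measure on $\Gamma$ multiplied by $1$, $\tau$ and $I-\tau\otimes\tau$ respectively. Such a vortex is expected to move by the \emph{binormal curvature flow}
\begin{equation}\label{BF}
\partial_t\gamma=\partial_\ell\gamma\times\partial_\ell^2\gamma,
\end{equation}
where $\ell$ is arclength. The two equations are linked by the identity
\begin{equation}\label{identity}
\frac{d}{dt}\int_\Lambda X\cdot\omega_\eps\,dx=\int_\Lambda\nabla\curl X:S_\eps\,dx,\qquad X\in C_c^\infty(\Lambda;\R^3).
\end{equation}
If we substitute the above values of $\omega_\eps$ and $S_\eps$, we obtain the weak form of \eqref{BF} studied by Jerrard \cite{Jerrard} and by Jerrard and Smets \cite{JS}. For a vector measure $T_t=\tau|T_t|$, it reads
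\begin{equation}\label{weakBF}
\frac{d}{dt}\int X\cdot dT_t=-\int\nabla\curl X:\tau\otimes\tau\,d|T_t|.
\end{equation}

For the \emph{parabolic} Ginzburg--Landau equation, the limit under the sole assumption \eqref{energy} was identified by Bethuel, Orlandi and Smets \cite{BOS}: the concentrated part of the energy moves by mean curvature in the sense of Brakke. To the best of our knowledge, the corresponding problem for \eqref{GP} has remained open. The closest result is that of Jerrard \cite{Jerrard}. He showed that the vorticity converges at all times to a rectifiable measure $T_t$. He obtained \eqref{weakBF} on the condition that the length of $T_t$ accounts for all of the energy, and he verified this condition for well-prepared round rings. The condition fails from the start for ill-prepared data, and there is no reason to expect it to survive a reconnection.

The difficulty is to identify the limit of $S_\eps$. Energy estimates give this limit only up to an error $\sqrt\delta$, where $\delta$ is the excess energy, because a deformation of the core changes the stress to first order and the energy to second order. When $\delta$ is of order one, they do not determine the form of the stress. Moreover, the monotonicity formula used in the parabolic theory is not available. We will show that the identity \eqref{identity} itself determines the form of the stress on the vortex set.

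\medskip

\emph{\textbf{Theorem 1} (The limiting equation for arbitrary data)}

\emph{Let $u_\eps$ be solutions of \eqref{GP} satisfying \eqref{energy}. Along a subsequence, $\omega_\eps(t)$ converges for every $t\in\R$ to an integral cycle $T_t=\tau|T_t|$, and $e_\eps\,dx\,dt$ converges to a measure $\mu_t\,dt$. Let $\mu_t=\theta|T_t|+\mu_t^s$ be the Lebesgue decomposition with respect to $|T_t|$. There exist a scalar function $\sigma$ and non-negative symmetric matrix-valued measures $R_t$ such that, for almost every $t$ and all test fields $X$,
\begin{equation}\label{limit}
\frac{d}{dt}\int X\cdot dT_t=-\int\sigma\,\nabla\curl X:\tau\otimes\tau\,d|T_t|+\int\nabla\curl X:dR_t,
\end{equation}
and
\begin{equation}\label{bounds}
\theta\geq1,\qquad 3-2\theta\leq\sigma\leq\theta,\qquad \tr R_t\leq2\mu_t^s.
\end{equation}}

\medskip

Theorem 1 is proved, in a more precise form, as Theorem \ref{main} below. Integral cycles are defined in Subsection \ref{rectifiable}. We call $\sigma$ the \emph{tension}. We emphasize that $R_t$ is singular with respect to $|T_t|$ by \eqref{bounds}. Thus, on the vortex set, the whole effect of the excess energy is contained in one scalar function.

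Our second result describes the motion when the limit is a smooth curve.

\medskip

\emph{\textbf{Theorem 2} (Excess energy only changes the speed)}

\emph{Suppose that, in some open set, $T_t$ is a fixed multiple of a smooth embedded closed curve $\Gamma_t$ which moves with bounded speed. Suppose also that, for almost every $t$,
\begin{equation}\label{thin}
\liminf_{r\to0}\ \frac1r\,\mu_t\big(\{x:0<\dist(x,\Gamma_t)<r\}\big)=0.
\end{equation}
Then, for almost every $t$, the tension is constant along $\Gamma_t$, and the normal velocity of $\Gamma_t$ is $\sigma(t)\,\partial_\ell\gamma\times\partial_\ell^2\gamma$.}

\medskip

The precise statement is Theorem \ref{smooth}. Condition \eqref{thin} puts no restriction on the energy carried by the curve itself. It holds, for example, if the remaining energy has a density in $L^2$. Finally, we will show that the tension does occur.

\medskip

\emph{\textbf{Theorem 3} (Vortex rings with anomalous speed)}

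\emph{Let $\theta>1$ and $\sigma:=\frac12\big(\frac3\theta-\theta\big)$. There is a sequence of solutions of \eqref{GP} with $E_\eps\to2\pi\theta$ whose vorticity converges, at every time $t$, to the unit circle $\{x_1^2+x_2^2=1,\ x_3=\sigma t\}$ with multiplicity one. All of the energy concentrates on this circle.}

\medskip

This is Theorem \ref{rings}. The flow \eqref{BF} moves the same circle with speed $1$, whereas $\sigma$ takes every value in $(-\infty,1)$. Since $\sigma=3-2\theta+O((\theta-1)^2)$, the lower bound in \eqref{bounds} is sharp to first order.

Let us note that \eqref{limit} is not a closed equation: we give no evolution law for $\sigma$ and $R_t$. By Theorem 3, the initial vorticity alone does not determine the limit. We also do not decide whether $R_t$ remains zero after well-prepared filaments reconnect.

\subsection{Physical interpretation}

Equation \eqref{GP} describes a Bose--Einstein condensate, and the zeros of $u_\eps$ are its quantized vortices. Energy which is invisible in the limiting length can be stored in short Kelvin waves on the filament, in sound, or in small vortex loops. Theorem 1 says that a filament carrying such excitations still behaves like a string. It transmits force only along its tangent, although its tension $\sigma$ may differ from its energy density $\theta$. Excitations away from the filament act through $R_t$. The slowing and reversal of a ring by Kelvin waves was observed numerically, for a vortex filament model, by Barenghi, H\"anninen and Tsubota \cite{BHT}.

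\subsection{Additional related results}

In two dimensions, the point vortex dynamics was derived for well-prepared data by Colliander and Jerrard \cite{CJ} and by Lin and Xin \cite{LX}. Serfaty \cite{Serfaty} treated a large number of vortices. The relation between excess energy and anisotropy of the stress was quantified by Kurzke and Spirn \cite{KS}.

In three dimensions, travelling rings and helices were constructed in \cite{BOSrings,Chiron,DPMR}. Jerrard and Smets derived the dynamics of leapfrogging rings \cite{JSleap} and of nearly parallel filaments \cite{JSpar}. Solutions exhibiting reconnection were constructed by Enciso and Peralta-Salas \cite{EP}. For the Euler equations, a conditional derivation of \eqref{BF} was given by Jerrard and Seis \cite{JSeis}.

At the level of curves, Jerrard and Smets \cite{JS} introduced generalized solutions of \eqref{BF} and proved weak--strong uniqueness. They also observed that fine oscillations can change the speed of a limit of binormal flows; see \cite{JS,JSmaps}. Theorem 3 transfers this phenomenon to \eqref{GP}, using curves from the family found by Kida \cite{Kida}. For the transfer we need the convergence of well-prepared solutions to a smooth embedded binormal flow. In Proposition \ref{prepared}, we deduce it from Theorem 1 and the test field of \cite{JS}. We claim no priority for that special case, since our subject is the dynamics when its hypotheses fail.

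\subsection{Main ideas of the proof}

In the limit, \eqref{identity} becomes the linear equation $\partial_tT=-\curl\dv S$ between two measures. We will blow it up, with parabolic scaling, at a typical point of the vortex set. There, the direction of $T$ and the density of $S$ with respect to $|T|$ become constant. Hence the blow-up is described by a single non-negative measure, which solves a system with constant coefficients and is a straight line at time zero. If the stress were anisotropic in the normal plane, the system would contain an equation of the form $\partial_s\nu=c(\partial_1^2-\partial_2^2)\nu$ with $c\neq0$. This is a backward heat equation in one direction, and it has no non-negative solution issuing from a line.

The idea of freezing the density of a constrained measure by a blow-up is taken from the work of Ambrosio and Soner \cite{AS} and of De Philippis and Rindler \cite{DR}. In our setting, the blow-up has to be controlled without a monotonicity formula. We will do this by a covering argument in the parabolic metric, and by using the equation to exclude concentration in time. Once the form of the stress is known, \eqref{bounds} follows from the product estimate of Sandier and Serfaty \cite{SS}.

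\subsection{Organization of the paper}

Section \ref{notation} collects the notation and the known results which we will use. In Section \ref{rigiditysection}, we prove the rigidity theorem. Theorem 1 is deduced from it in Section \ref{limitsection}. Section \ref{smoothsection} concerns smooth filaments and contains the proof of Theorem 2. In Section \ref{ringsection}, we construct the rings of Theorem 3.

\section{Notation and known facts from geometric measure theory and Ginzburg--Landau theory}\label{notation}

For matrices $A$ and $B$, we write $A:B=\sum_{j,k}A_{jk}B_{jk}$, and $|A|$ denotes the operator norm. If $B$ is symmetric and non-negative, then $|A:B|\leq|A|\tr B$. All measures are Radon measures, and they converge by duality with $C_c$. For a vector measure $T$, we abbreviate $T(X):=\int X\cdot dT$. The restriction of a measure $\mu$ to a set $A$ is $\mu\res A$.

\subsection{Rectifiable measures}\label{rectifiable}

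We call a vector measure $T$ \emph{rectifiable} if $T=m\tau\,\HH\res\Gamma$, where $\Gamma$ is countably $1$-rectifiable, $m>0$, and $\tau$ is a unit tangent field. It is an \emph{integral cycle} if, in addition, $m$ is integer-valued, $|T|$ is finite and $\dv T=0$. For an oriented closed curve $\Gamma$, we write $[\Gamma]:=\tau\,\HH\res\Gamma$.

A rectifiable measure has a tangent line almost everywhere \cite[Chapter 2]{AFP}. In other words, for $|T|$-almost every $x_0$ and all $X\in C_c(\R^3;\R^3)$,
\begin{equation}\label{tangent}
\lim_{r\to0}\frac1r\int X\Big(\frac{x-x_0}{r}\Big)\cdot dT(x)=m(x_0)\int_\R X\big(\ell\tau(x_0)\big)\cdot\tau(x_0)\,d\ell.
\end{equation}

\subsection{The Gross--Pitaevskii flow}

For data of finite energy, \eqref{GP} is globally well-posed, by Bourgain \cite{Bourgain} on $\T^3$ and by G\'erard \cite{Gerard} on $\R^3$. The flow conserves the energy, is continuous in the energy space, and propagates $H^2$ regularity. By a solution we always mean one given by these results.

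For a regular solution, a direct computation gives
\[
\partial_t\operatorname{Im}(\bar u_\eps\nabla u_\eps)=-2\pi\dv S_\eps+\frac{1}{2|\log\eps|}\nabla\Big(\Delta|u_\eps|^2-\frac{|u_\eps|^4}{\eps^2}\Big).
\]
Pairing with $\curl X$ yields \eqref{identity}. In time-integrated form, \eqref{identity} extends to all solutions by continuity of the flow. We also note that
\begin{equation}\label{trace}
S_\eps\geq0,\qquad\tr S_\eps\leq2e_\eps.
\end{equation}

\subsection{Compactness of the vorticity}

The following static result is local, so it applies to both choices of $\Lambda$. Parts i) and ii) are due to Jerrard and Soner \cite{JSoner}; see also Alberti, Baldo and Orlandi \cite{ABO}. Part iii) is the product estimate \cite[Theorem 1]{SS} for the fields $\varphi a$ and $\varphi b$, combined with $2xy\leq x^2+y^2$.

\begin{proposition}\label{static}
Let $\eps\to0$ along a sequence, and let $u_\eps\in H^1_{loc}(\Lambda;\mathbb{C})$ satisfy \eqref{energy}.
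\begin{itemize}
\item[i)] A subsequence of $\omega_\eps$ converges in the sense of distributions.
\item[ii)] If $\omega_\eps\to T$, then $T$ is an integral cycle and $|T|(\Lambda)\leq\liminf E_\eps$.
\item[iii)] If $\omega_\eps\to T$, then for all $a,b\in\R^3$ and all real $\varphi\in C_c(\Lambda)$,
\[
2\int\varphi^2\,(a\times b)\cdot dT\leq\liminf_{\eps\to0}\int\varphi^2\,(a\cdot S_\eps a+b\cdot S_\eps b)\,dx.
\]
\end{itemize}
\end{proposition}

\section{A rigidity result for the stress}\label{rigiditysection}

In this section, we work on $\R^3$ and make no reference to \eqref{GP}. Let $(T_t)_{t\in\R}$ be rectifiable vector measures with $\dv T_t=0$, and let $(S_t)_{t\in\R}$ be a measurable family of symmetric matrix-valued measures. We assume that their masses on each ball are bounded uniformly in $t$, and that
\begin{equation}\label{linear}
T_{t_2}(X)-T_{t_1}(X)=\int_{t_1}^{t_2}\!\!\int\nabla\curl X:dS_t\,dt
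\end{equation}
for all $t_1,t_2\in\R$ and $X\in C_c^\infty(\R^3;\R^3)$.

In particular, $t\mapsto T_t$ is weakly continuous, and $\nu:=|T_t|\,dt$ is a measure on $\R\times\R^3$. We write
\begin{equation}\label{decomposition}
T_t\,dt=\tau\,\nu,\qquad S:=S_t\,dt=M\nu+R,
\end{equation}
where $\tau$ and $M$ are Borel functions and $R$ is singular with respect to $\nu$. For almost every $t$, the field $\tau(t,\cdot)$ is the orientation of $T_t$.

\begin{theorem}[Axial symmetry of the stress]\label{rigidity}
There are scalar functions $\alpha$ and $\sigma$ such that
\[
M=\alpha I-\sigma\,\tau\otimes\tau\qquad\nu\text{-almost everywhere}.
\]
\end{theorem}

\subsection{Parabolic densities}

For $z=(t,x)$, let
\[
Q_r(z):=[t-r^2,t+r^2]\times\overline{B_r(x)}.
\]
These are the closed balls of the metric $\max\{|t-t'|^{1/2},|x-x'|\}$. We call a set $Z\subseteq\R\times\R^3$ \emph{negligible} if its slice $Z_t$ satisfies $\HH(Z_t)=0$ for almost every $t$. Countable unions of negligible sets are negligible. Since $|T_t|\ll\HH$, a negligible set has $|T_t|$-null slices for almost every $t$.

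\begin{lemma}\label{density}
Let $\eta$ be a non-negative measure on $\R\times\R^3$, and let $D\eta(z):=\limsup_{r\to0}r^{-3}\eta(Q_r(z))$.
\begin{itemize}
\item[i)] The set $\{D\eta=\infty\}$ is negligible.
\item[ii)] If $A$ is a Borel set with $\eta(A)=0$, then $A\cap\{D\eta>0\}$ is negligible.
\end{itemize}
\end{lemma}

\begin{proof}
We first claim that $Z$ is negligible if it has covers by cylinders $Q_{r_i}(t_i,x_i)$ with $\sum_ir_i^3$ arbitrarily small. Given such a cover, the slice $Z_t$ is covered by balls whose diameters add up to
\[
h(t):=\sum_i2r_i\,\mathbf{1}_{\{|t-t_i|\leq r_i^2\}},\qquad\text{and}\qquad\int h\,dt=4\sum_ir_i^3.
\]
We apply Fatou's lemma to a sequence of covers and find that $\liminf h(t)=0$ for almost every $t$. This proves the claim.

Now let $O$ be open and $K>0$. Every $z\in O\cap\{D\eta>K\}$ is the center of a cylinder $Q_r(z)\subseteq O$ with $r\leq1$ and $\eta(Q_r(z))>Kr^3$. By the $5r$-covering lemma in metric spaces \cite[Theorem 1.2]{Heinonen}, we can select disjoint cylinders $Q_{r_i}(z_i)$ among these such that the $Q_{5r_i}(z_i)$ cover $O\cap\{D\eta>K\}$. Then
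\[
\sum_i(5r_i)^3\leq125\,\eta(O)/K.
\]
For i), we fix a bounded $O$ and let $K\to\infty$. For ii), we fix $K$ and choose $O\supseteq A$ with $\eta(O)$ arbitrarily small. In both cases, we conclude by taking a countable union.
\end{proof}

\begin{lemma}\label{goodpoints}
For almost every $t_0$ and $|T_{t_0}|$-almost every $x_0$, the point $z=(t_0,x_0)$ has the following properties as $r\to0$:
\begin{itemize}
\item[a)] $\nu(Q_r(z))=O(r^3)$.
\item[b)] $\displaystyle\int_{Q_r(z)}\big(|\tau-\tau(z)|+|M-M(z)|\big)\,d\nu+|R|(Q_r(z))=o(r^3)$.
\item[c)] $T_{t_0}$ satisfies \eqref{tangent} at $x_0$, with direction $\tau(z)$ and some $m>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Property a) follows from Lemma \ref{density} i), and c) is \eqref{tangent}. For b), let $F:=(\tau,M)$ with the norm $|F|=|\tau|+|M|$, and let $N$ be a $\nu$-null Borel set which carries $R$. Given $n\in\mathbb{N}$, we partition the complement of $N$ into countably many Borel sets $A$, on each of which $F$ oscillates by at most $1/n$. The measure
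\[
\eta_A:=(1+|F|)\,\nu\res A^c+|R|
\]
vanishes on $A$. For $z\in A$, the left-hand side of b) is at most
\[
\frac1n\,\nu(Q_r(z))+(1+|F(z)|)\,\eta_A(Q_r(z)).
\]
By Lemma \ref{density} ii), the second term is $o(r^3)$ outside a negligible set. We discard these sets for all $n$ and $A$, use a), and let $n\to\infty$.
\end{proof}

\subsection{The blow-up limit}

Let us fix a point $z$ as in Lemma \ref{goodpoints}. After a translation and a rotation, we may assume that $z=(0,0)$ and $\tau(z)=e_3$. We write $M_0:=M(z)$ and $L:=\R e_3$.

\begin{lemma}\label{blowup}
There is a weakly continuous family $(\bar\nu_s)_{s\in\R}$ of non-negative measures on $\R^3$ such that $\bar\nu_0=m\,\HH\res L$ and
\begin{equation}\label{frozen}
\frac{d}{ds}\int X_3\,d\bar\nu_s=\int\nabla\curl X:M_0\,d\bar\nu_s
\end{equation}
for every $s\in\R$ and every $X\in C_c^\infty(\R^3;\R^3)$.
\end{lemma}

\begin{proof}
We define $T_s^r(X):=r^{-1}T_{r^2s}(X(\cdot/r))$. Let $\nu^r$ and $S^r$ be the images of $r^{-3}\nu$ and $r^{-3}S$ under the map $(t,x)\mapsto(t/r^2,x/r)$. Equation \eqref{linear} is invariant under this scaling, so that
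\begin{equation}\label{scaled}
T^r_s(X)=T^r_0(X)+\int_0^s\!\!\int\nabla\curl X:dS^r.
\end{equation}
By a), the measures $\nu^r$ are locally bounded as $r\to0$. Hence $\nu^r\to\bar\nu$ along a sequence. By b), the differences $T^r_s\,ds-e_3\nu^r$ and $S^r-M_0\nu^r$ tend to zero in total variation on compact sets. In particular, for $\psi\in C_c(\R)$,
\begin{equation}\label{weaklimit}
\int\psi(s)\,T^r_s(X)\,ds\to\int\psi(s)X_3(x)\,d\bar\nu(s,x).
\end{equation}

We next exclude concentration in time. By c), $T^r_0(X)$ converges to $m\int_LX_3\,d\HH$. It follows from \eqref{scaled} that $T^r_s(X)$ is bounded, uniformly for small $r$ and for $s$ in bounded sets. We take $X=\chi e_3$ in \eqref{weaklimit}, with $\chi\geq0$ equal to one on a given ball. This shows that the time marginal of $\bar\nu$ over that ball has a locally bounded density. Therefore $\bar\nu(\{s\}\times\R^3)=0$ for every $s$.

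We can now pass to the limit in \eqref{scaled} for every $s$:
\begin{equation}\label{gX}
T^r_s(X)\to g_X(s):=m\int_LX_3\,d\HH+\int_0^s\!\!\int\nabla\curl X:M_0\,d\bar\nu.
\end{equation}
The function $g_X$ is continuous. By \eqref{weaklimit} and bounded convergence,
\[
\int\psi\,g_X\,ds=\int\psi X_3\,d\bar\nu.
\]
Consequently, $g_X$ depends only on $X_3$, and $g_X(s)\geq0$ for all $s$ whenever $X_3\geq0$. A non-negative distribution is a measure, so $g_X(s)=\int X_3\,d\bar\nu_s$ for some $\bar\nu_s\geq0$. The family $\bar\nu_s$ is weakly continuous, $\bar\nu=\bar\nu_s\,ds$, and $\bar\nu_0=m\,\HH\res L$. The inner integral in \eqref{gX} is thus a continuous function of time, and \eqref{frozen} follows by differentiation.
\end{proof}

\subsection{The proof of Theorem \ref{rigidity}}

\begin{proof}
Let $z$ and $\bar\nu_s$ be as above. We choose $\chi(x)=\chi_1(x_1,x_2)\chi_2(x_3)$, where $\chi_1,\chi_2\geq0$ are smooth and compactly supported, $\chi_1=1$ near the origin, and $\int\chi_2=1$. For $a\perp e_3$ and $b\in\R^3$ with $b_3\geq0$, let
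\[
X(x):=\chi(x)\,(a\cdot x)^2\,b.
\]
Then $X_3\geq0$ everywhere and $X_3=0$ on $L$. Hence the function $s\mapsto\int X_3\,d\bar\nu_s$ is non-negative on $\R$ and vanishes at $s=0$. Its derivative at $s=0$ must be zero.

Since $a\cdot x$ vanishes on $L$, we have there
\[
\nabla\curl X:M_0=2\chi_2(x_3)\,M_0a\cdot(a\times b).
\]
By \eqref{frozen}, it follows that
\[
0=2m\,M_0a\cdot(a\times b)=2m\,(M_0a\times a)\cdot b.
\]
The admissible vectors $b$ span $\R^3$, so $M_0a\times a=0$. In other words, every non-zero vector in the plane $e_3^\perp$ is an eigenvector of $M_0$. Thus $M_0$ acts on this plane as multiplication by some number $\alpha$. As $M_0$ is symmetric, $e_3$ is an eigenvector as well, and $M_0=\alpha I-\sigma e_3\otimes e_3$.

The set of points at which $M$ has the asserted form is Borel. We have shown that its complement has $|T_t|$-null slices for almost every $t$, so this complement is $\nu$-null.
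\end{proof}

\begin{remark}
The proof also shows that the blow-up is stationary. Since $\dv T_t=0$, we have $\partial_3\bar\nu_s=0$. The right-hand side of \eqref{frozen} equals $-\sigma\int\partial_3(\curl X)_3\,d\bar\nu_s=0$, and so $\bar\nu_s=m\,\HH\res L$ for all $s$.
\end{remark}

\section{The limiting equation for arbitrary data}\label{limitsection}

We will now prove Theorem 1 in the following form.

\begin{theorem}[The limiting equation]\label{main}
Let $u_\eps$ be solutions of \eqref{GP} satisfying \eqref{energy}, with $\eps\to0$ along a sequence. There is a subsequence along which $E_\eps\to E$ and the following statements hold.
\begin{itemize}
\item[i)] For every $t\in\R$, $\omega_\eps(t)$ converges in the sense of distributions to an integral cycle $T_t=\tau|T_t|$ with $|T_t|(\Lambda)\leq E$.
\item[ii)] $e_\eps\,dx\,dt\to\mu_t\,dt$ and $S_\eps\,dx\,dt\to S_t\,dt$, where $\mu_t(\Lambda)\leq E$.
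\item[iii)] For almost every $t$,
\[
\mu_t=\theta|T_t|+\mu^s_t,\qquad S_t=(\alpha I-\sigma\,\tau\otimes\tau)|T_t|+R_t,
\]
where $\mu_t^s$ is singular with respect to $|T_t|$, $R_t\geq0$, $\tr R_t\leq2\mu_t^s$, and
\[
1\leq\alpha\leq\theta,\qquad3\alpha-2\theta\leq\sigma\leq\alpha.
\]
\item[iv)] The function $t\mapsto T_t(X)$ is Lipschitz for every $X\in C_c^\infty(\Lambda;\R^3)$. For almost every $t$, \eqref{limit} holds for all such $X$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{static} i), \eqref{energy} and \eqref{trace}, we can extract a subsequence along which $E_\eps$, $\omega_\eps(0)$, $e_\eps\,dx\,dt$ and $S_\eps\,dx\,dt$ converge. We call the last two limits $\mu$ and $S$. They satisfy $S\geq0$, $\tr S\leq2\mu$, and $\mu(J\times\Lambda)\leq E|J|$ for every open interval $J$. This gives ii).

In particular, $\mu$ does not charge time slices. We can therefore pass to the limit in \eqref{identity} integrated over $(0,t)$. It follows that $\omega_\eps(t)$ converges for every $t$, and that the limits $T_t$ satisfy \eqref{linear}. Proposition \ref{static} ii) now gives i).

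We apply Theorem \ref{rigidity}, after lifting all measures periodically to $\R^3$ if $\Lambda=\T^3$. In the notation of \eqref{decomposition}, we obtain $M=\alpha I-\sigma\tau\otimes\tau$. Let $\mu=\theta\nu+\mu^s$ be the Lebesgue decomposition. The inequalities $S\geq0$ and $\tr S\leq2\mu$ hold separately for the absolutely continuous and the singular parts. Hence $R\geq0$, $\tr R\leq2\mu^s$, and
\begin{equation}\label{algebra}
\alpha-\sigma\geq0,\qquad3\alpha-\sigma\leq2\theta\qquad\nu\text{-almost everywhere}.
\end{equation}

It remains to bound $\alpha$ from below. Let $\varphi\in C_c(\R\times\Lambda)$. We apply Proposition \ref{static} iii) at each time, integrate in $t$, and use Fatou's lemma:
\[
2\int\varphi^2\,(a\times b)\cdot\tau\,d\nu\leq\int\varphi^2\,d(a\cdot Sa+b\cdot Sb).
\]
Taking densities, we find that $2(a\times b)\cdot\tau\leq a\cdot Ma+b\cdot Mb$ holds $\nu$-almost everywhere for all rational $a$ and $b$. By continuity, it holds at the same points for all $a$ and $b$. We choose $a,b$ orthonormal with $a\times b=\tau$ and obtain $\alpha\geq1$. Subtracting the inequalities in \eqref{algebra} gives $\alpha\leq\theta$. Both singular parts are carried by one $\nu$-null Borel set, so disintegration in time yields iii).

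Finally, by \eqref{linear} and the bound on $S_t$, for almost every $t$ we have
\begin{equation}\label{derivative}
\frac{d}{dt}T_t(X)=\int\nabla\curl X:dS_t
\end{equation}
for all $X$ in a countable $C^2$-dense family, and hence for all $X$. Since $\nabla\curl X:I=\dv\curl X=0$, the term containing $\alpha$ drops out. This proves iv).
\end{proof}

The bounds \eqref{bounds} are contained in iii). They show that the error in \eqref{weakBF} is linear in the excess energy.

\begin{corollary}\label{linearerror}
For almost every $t$ and all $X\in C_c^\infty(\Lambda;\R^3)$,
\[
\Big|\frac{d}{dt}T_t(X)+\int\nabla\curl X:\tau\otimes\tau\,d|T_t|\Big|\leq2\|\nabla\curl X\|_{L^\infty}\big(E-|T_t|(\Lambda)\big).
\]
\end{corollary}

\begin{proof}
By \eqref{bounds}, $|\sigma-1|\leq2(\theta-1)$ and $\tr R_t\leq2\mu_t^s$. Moreover,
\[
\int(\theta-1)\,d|T_t|+\mu_t^s(\Lambda)=\mu_t(\Lambda)-|T_t|(\Lambda)\leq E-|T_t|(\Lambda).\qedhere
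\]
\end{proof}

\section{The motion of a smooth filament}\label{smoothsection}

In this section, $T_t$, $\mu_t$, $S_t$ and $E$ are as in Theorem \ref{main}. Given a smooth embedded closed curve $\Gamma$, we denote by $\tau$ its unit tangent and by $k=\partial_\ell\tau$ its curvature vector. Near $\Gamma$, we let $P(x)$ be the nearest point of $\Gamma$, $y:=x-P(x)$ and $d:=|y|$. Fields defined along $\Gamma$ are extended by composition with $P$.

\subsection{Filaments with excess energy}

\begin{theorem}[Constancy of the tension]\label{smooth}
Let $J$ be an open interval, $U\subseteq\Lambda$ an open set, and $\gamma:J\times\R/\Z\to U$ a Lipschitz map. Suppose that $T_t\res U=m[\Gamma_t]$ for $t\in J$, where $m\in\mathbb{N}$ is fixed and $\Gamma_t$ is the curve $\gamma(t,\cdot)$. Suppose that, for almost every $t\in J$, the map $\gamma(t,\cdot)$ is a smooth embedding and \eqref{thin} holds. Then, for almost every $t\in J$, the tension equals a constant $\sigma(t)$ almost everywhere on $\Gamma_t$, and
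\[
\partial_t\gamma-(\partial_t\gamma\cdot\tau)\tau=\sigma(t)\,\tau\times k.
\]
\end{theorem}

\begin{proof}
Let $w:=\partial_t\gamma$. By Stokes' theorem and \eqref{derivative}, for almost every $t$,
\begin{equation}\label{balance}
m\int_{\Gamma_t}\curl X\cdot(w\times\tau)\,d\ell=\int\nabla\curl X:dS_t
\end{equation}
for all $X\in C_c^\infty(U;\R^3)$. We fix such a time, at which the other hypotheses and Theorem \ref{main} iii) also hold, and we write $\Gamma=\Gamma_t$.

\emph{Step 1: Localization to the curve.} Let $X$ be smooth near $\Gamma$ and vanish on $\Gamma$. Let $\zeta\in C_c^\infty([0,1))$ equal one near zero. The field $X_r:=\zeta(d/r)X$ agrees with $X$ near $\Gamma$. Since $|X|\leq Cd$, it satisfies $|\nabla^2X_r|\leq C/r$. We insert $X_r$ in \eqref{balance}. The contribution of the complement of $\Gamma$ is at most $Cr^{-1}\mu_t(\{0<d<r\})$, which tends to zero along a sequence by \eqref{thin}. Therefore
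\begin{equation}\label{oncurve}
m\int_\Gamma\curl X\cdot(w\times\tau)\,d\ell=\int_\Gamma\nabla\curl X:dS_t.
\end{equation}

\emph{Step 2: The form of $S_t\res\Gamma$.} Theorem \ref{rigidity} describes only the absolutely continuous part of this measure, so we argue directly. Write $S_t\res\Gamma=N\lambda$ with $\lambda:=\tr S_t\res\Gamma$. Let $a$ and $b$ be smooth fields along $\Gamma$, with $a$ normal, and take $X=(a\cdot y)^2b$. On $\Gamma$, we have $\curl X=0$ and $\nabla\curl X:N=2(Na\times a)\cdot b$. As $b$ is arbitrary, \eqref{oncurve} gives $Na\times a=0$ $\lambda$-almost everywhere. We use this for $a=n_1$, $n_2$ and $n_1+n_2$, where $n_1,n_2$ is a smooth normal frame. It follows that
\[
S_t\res\Gamma=I\,\lambda_1-\tau\otimes\tau\,\lambda_2
\]
for scalar measures $\lambda_1,\lambda_2$. The part of $\lambda_2$ which is absolutely continuous with respect to $d\ell$ is $m\sigma\,d\ell$.

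\emph{Step 3: The balance of forces.} Let $Y$ be any smooth field along $\Gamma$, and put
\[
A:=Y-\tfrac12(Y\cdot\tau)\tau,\qquad X:=A\times y.
\]
On $\Gamma$, the field $X$ vanishes and
\[
\curl X=\sum_{i=1}^2n_i\times(A\times n_i)=A+(A\cdot\tau)\tau=Y.
\]
Hence \eqref{oncurve} becomes
\[
m\int_\Gamma Y\cdot(w\times\tau)\,d\ell=-\int_\Gamma\tau\cdot\partial_\ell Y\,d\lambda_2.
\]
The choice $Y=\varphi\tau$ gives $\int\partial_\ell\varphi\,d\lambda_2=0$ for all smooth $\varphi$. Thus $\lambda_2$ is a constant multiple of $d\ell$, which means that $\sigma$ is constant and $\lambda_2=m\sigma\,d\ell$. An integration by parts now shows that $w\times\tau=\sigma k$. We take the cross product with $\tau$ to conclude.
\end{proof}

\subsection{Filaments without excess energy}

Let $\gamma(t,\ell)$ be a smooth solution of \eqref{BF} on a compact time interval $J$ containing $0$, parametrized by arclength. We assume that the curves $\Gamma_t$ are closed and embedded. The next lemma is due to Jerrard and Smets \cite{JS}; we include the computation.

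\begin{lemma}\label{testfield}
There is a smooth, compactly supported field $X(t,x)$ with $X=\tau$ on $\Gamma_t$ and $|X|<1$ elsewhere, such that
\[
\big|\partial_tX\cdot\xi-\nabla\curl X:\xi\otimes\xi\big|\leq C\,(1-X\cdot\xi)
\]
for all $t\in J$, $x\in\Lambda$ and unit vectors $\xi$.
\end{lemma}

\begin{proof}
Let $X:=f(d^2)\tau$. Here $f$ is smooth and non-increasing, $f(q)=1-q$ near $q=0$, and $f(d^2)$ vanishes outside a small tubular neighborhood. We write $\xi=\tau+\eta$, so that $\eta\cdot\tau=-|\eta|^2/2$. When $d$ and $|\eta|$ are small, $1-X\cdot\xi\geq c(d^2+|\eta|^2)$. Otherwise, $1-X\cdot\xi$ is bounded below. It therefore suffices to show that the left-hand side is $O(d^2+|\eta|^2)$.

Let $\ell(x)$ be the arclength coordinate of $P(x)$. Then $\nabla\ell=\tau/(1-k\cdot y)$, and near $\Gamma_t$,
\[
Y:=\curl X=\tau\times\Big(2y+\frac{1-d^2}{1-k\cdot y}\,k\Big).
\]
Differentiating $Y\cdot\tau=0$ gives $\tau\cdot\partial_vY=-(Y\cdot k)(v\cdot\nabla\ell)$ for every vector $v$. We also have $Y\cdot k=-2y\cdot(\tau\times k)$, and $Y=\tau\times k$ on $\Gamma_t$. Consequently,
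\begin{equation}\label{expansion}
\nabla Y:\xi\otimes\xi=2y\cdot(\tau\times k)+\eta\cdot\partial_\ell(\tau\times k)+O(d^2+|\eta|^2).
\end{equation}
On the other hand, $\partial_t(d^2)=-2y\cdot(\tau\times k)$ by \eqref{BF}. Differentiating $y\cdot\tau=0$ in time gives $\partial_t\ell=O(d)$. Hence the time derivative of the extended field $\tau$ equals $\partial_\ell(\tau\times k)+O(d)$, and it is orthogonal to $\tau$. It follows that $\partial_tX\cdot\xi$ also equals the right-hand side of \eqref{expansion}.
\end{proof}

\begin{proposition}\label{prepared}
Suppose that $T_0=[\Gamma_0]$ and $E=\HH(\Gamma_0)$. Then $T_t=[\Gamma_t]$ for all $t\in J$, and $\mu_t=\HH\res\Gamma_t$ for almost every $t\in J$.
\end{proposition}

\begin{proof}
Let $X$ be as in Lemma \ref{testfield}, and denote the orientation of $T_t$ by $\xi$. Following \cite{JS}, we consider
\[
D(t):=E-T_t(X(t))=\big(E-|T_t|(\Lambda)\big)+\int(1-X\cdot\xi)\,d|T_t|.
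\]
Both terms on the right are non-negative, and $D(0)=0$. The function $D$ is Lipschitz. By Corollary \ref{linearerror} and Lemma \ref{testfield}, $|D'|\leq CD$ almost everywhere, so $D\equiv0$.

It follows that $T_t$ has mass $E$, is carried by $\Gamma_t$, and has the same orientation. Since $\dv T_t=0$, its multiplicity is constant. The flow \eqref{BF} preserves length, so this constant is one. Finally, $\mu_t\geq|T_t|$ and $\mu_t(\Lambda)\leq E$, which gives $\mu_t=|T_t|$.
\end{proof}

\section{Vortex rings with anomalous speed}\label{ringsection}

We use cylindrical coordinates $(\rho,\phi,z)$ about the $x_3$-axis. Let $C_h$ be the circle $\{\rho=1,\ z=h\}$, oriented by increasing $\phi$.

\begin{theorem}[Realization of the tension]\label{rings}
Let $\theta>1$ and $\sigma:=\frac12\big(\frac3\theta-\theta\big)$. There exist $\eps_n\to0$ and solutions $u_{\eps_n}$ of \eqref{GP} with smooth initial data, such that $E_{\eps_n}\to2\pi\theta$ and the limits in Theorem \ref{main} are
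\[
T_t=[C_{\sigma t}],\qquad\mu_t=\theta\,\HH\res C_{\sigma t}.
\]
The tension of this limit equals $\sigma$.
\end{theorem}

\subsection{Coiled rings}

We first construct finely coiled curves which move rigidly under \eqref{BF}. They belong to Kida's family \cite{Kida}; see also \cite{JSmaps}.

\begin{lemma}\label{coils}
For all large $n$, there is a global smooth solution $\Gamma^n_t$ of \eqref{BF}, consisting of embedded closed curves, such that for every $t$, as $n\to\infty$,
\[
[\Gamma^n_t]\to[C_{\sigma t}],\qquad\HH\res\Gamma^n_t\to\theta\,\HH\res C_{\sigma t},\qquad\HH(\Gamma^n_t)\to2\pi\theta.
\]
Moreover, $\Gamma_0^n$ lies in the ball $B_2(0)$.
\end{lemma}

\begin{proof}
Let $c:=1/\theta$. For small $\delta>0$ and $V$ near $\sigma$, consider the Killing field $B:=Ve_z+\delta^{-1}\rho\,e_\phi$. Let $\gamma(\ell)$ solve
\[
\gamma''=B(\gamma)\times\gamma',
\]
with $\rho=1$, $\phi=z=0$, $\rho'=-\sqrt{1-c^2}$, $\phi'=c$ and $z'=0$ at $\ell=0$. Then $|\gamma'|=1$ and $B\cdot\gamma'=c/\delta$ for all $\ell$. It follows that
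\[
\gamma'\times\gamma''=B-(c/\delta)\gamma'.
\]
Hence, if $\Psi_t$ is the screw motion generated by $B$, then $\Psi_t(\gamma(\ell-ct/\delta))$ solves \eqref{BF}. We will choose $\delta$ and $V$ so that $\gamma$ is closed.

Put $q:=z'$. The vertical component of the equation reads $q'=-\delta^{-1}\rho\rho'$. Together with the conservation of $B\cdot\gamma'$, this gives
\begin{equation}\label{integrals}
\rho^2=1-2\delta q,\qquad\rho^2\phi'=c-\delta Vq.
\end{equation}
Since $|q|\leq1$, we obtain $\rho=1+O(\delta)$ and $\phi'=c+O(\delta)$. The radial component reads
\[
(\rho\rho')'=1-q^2+\delta^{-1}\rho^2q-V\rho^2\phi'.
\]
Let a dot denote differentiation with respect to $\ell/\delta$. Using \eqref{integrals}, we arrive at
\begin{equation}\label{oscillator}
\ddot q=-(1+\delta^2V^2)\,q+\delta\,(cV-1+3q^2),\qquad q(0)=0,\quad\dot q(0)=\sqrt{1-c^2}.
\end{equation}

For $\delta=0$, the solution of \eqref{oscillator} is $\sqrt{1-c^2}$ times a sine. For small $|\delta|$, the orbit lies on a closed regular level curve of the conserved energy of \eqref{oscillator}. So $q$ is periodic, and its period $p(\delta,V)=2\pi+O(\delta)$ is smooth in the parameters. Denote by $\langle\cdot\rangle$ the mean over a period, and let
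\[
G(\delta,V):=cV-1+3\langle q^2\rangle.
\]
Then $G(0,V)=cV+\frac12(1-3c^2)=c(V-\sigma)$. By the implicit function theorem, $G$ vanishes along a smooth curve $V=V(\delta)$ with $V(0)=\sigma$. For this choice, the mean of \eqref{oscillator} gives $\langle q\rangle=0$. Hence $\rho$, $z$ and $\phi'$ are periodic in $\ell$ with period $\delta p$, and $z=O(\delta)$.

Over one period, $\phi$ increases by $2\pi c\delta+O(\delta^2)$, and this increment is continuous in $\delta$. For all large $n$, it therefore equals $2\pi/n$ for some $\delta=\delta_n$, where $\delta_n\to0$. The curve then closes smoothly after $n$ periods. It is a graph over $\phi\in\R/2\pi\Z$, and so it is embedded.

The same holds for its image $\Gamma_t^n$ under $\Psi_t$. This image satisfies
\[
\rho=1+O(\delta_n),\qquad z=V(\delta_n)t+O(\delta_n),\qquad d\ell=(\theta+O(\delta_n))\,d\phi.
\]
Thus the curves, parametrized by $\phi$, converge uniformly to $C_{\sigma t}$ with bounded length. The three limits follow.
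\end{proof}

These curves have diameter less than $2\pi$, so they remain embedded when projected to $\T^3$.

\subsection{The proof of Theorem \ref{rings}}

\begin{proof}
We fix $n$ and construct well-prepared data for $\Gamma=\Gamma_0^n$ in the standard way. The Biot--Savart field
\[
v(x):=\frac12\int_\Gamma\frac{\tau(x')\times(x-x')}{|x-x'|^3}\,d\ell(x')
\]
satisfies $\curl v=2\pi[\Gamma]$, and $|v|\leq d^{-1}+C|\log d|$ near $\Gamma$. Its circulations lie in $2\pi\Z$, so $v=\operatorname{Im}(\bar g\nabla g)$ for a smooth map $g:\R^3\setminus\Gamma\to S^1$. Outside $B_2(0)$, the map $g$ has a single-valued phase. Cutting off this phase, we arrange that $g=1$ outside $B_3(0)$. We can then regard $g$ as a map on $\Lambda\setminus\Gamma$.

Let $\zeta$ be smooth, with $\zeta=0$ near $0$ and $\zeta=1$ on $[1,\infty)$. Let $u^n_\eps$ be the solution of \eqref{GP} with initial data $\zeta(d/\eps)\,g$. Integration in tubular coordinates shows that its energy is at most $\HH(\Gamma)+O(|\log\eps|^{-1})$. The initial momentum converges in $L^1$ to $\operatorname{Im}(\bar g\nabla g)$, so the initial vorticity converges to $[\Gamma]$. By Proposition \ref{static} ii), the energy converges to $\HH(\Gamma)$.

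Proposition \ref{prepared} applies to every subsequence and every compact time interval. Hence, as $\eps\to0$, the vorticity of $u_\eps^n$ converges to $[\Gamma^n_t]$ for every $t$, and its energy measure converges to $\HH\res\Gamma^n_t\,dt$.

We now enumerate the rational times and countable dense families of test functions. We choose $\eps_n<1/n$ so small that the errors in these two limits are less than $1/n$ for the first $n$ times and test functions, and that the energy is within $1/n$ of $\HH(\Gamma_0^n)$. By Lemma \ref{coils}, the energies of $u^n_{\eps_n}$ converge to $2\pi\theta$. We pass to a subsequence as in Theorem \ref{main}. Lemma \ref{coils} identifies $\mu_t\,dt$, and it identifies $T_t$ at rational times. Since $t\mapsto T_t$ is weakly continuous, $T_t=[C_{\sigma t}]$ for all $t$.

Finally, \eqref{thin} holds trivially and $\tau\times k=e_z$ on these circles. By Theorem \ref{smooth}, the tension equals $\sigma$.
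\end{proof}

\begin{remark}
For $\theta=\sqrt3$, the limiting ring is at rest. For $\theta>\sqrt3$, the tension is negative, and the ring travels in the direction opposite to its binormal.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABO} G. Alberti, S. Baldo, G. Orlandi, \emph{Variational convergence for functionals of Ginzburg--Landau type}, Indiana Univ. Math. J. 54 (2005), 1411--1472.

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AS} L. Ambrosio, H. M. Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 25 (1997), 27--49.

\bibitem{BHT} C. F. Barenghi, R. H\"anninen, M. Tsubota, \emph{Anomalous translational velocity of vortex ring with finite-amplitude Kelvin waves}, Phys. Rev. E 74 (2006), 046303.

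\bibitem{BOSrings} F. Bethuel, G. Orlandi, D. Smets, \emph{Vortex rings for the Gross--Pitaevskii equation}, J. Eur. Math. Soc. 6 (2004), 17--94.

\bibitem{BOS} F. Bethuel, G. Orlandi, D. Smets, \emph{Convergence of the parabolic Ginzburg--Landau equation to motion by mean curvature}, Ann. of Math. 163 (2006), 37--163.

\bibitem{Bourgain} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{Chiron} D. Chiron, \emph{Vortex helices for the Gross--Pitaevskii equation}, J. Math. Pures Appl. 84 (2005), 1555--1647.

\bibitem{CJ} J. E. Colliander, R. L. Jerrard, \emph{Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation}, Int. Math. Res. Not. (1998), 333--358.

\bibitem{DPMR} J. D\'avila, M. del Pino, M. Medina, R. Rodiac, \emph{Interacting helical traveling waves for the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e C 39 (2022).

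\bibitem{DR} G. De Philippis, F. Rindler, \emph{On the structure of $\mathcal{A}$-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.

\bibitem{EP} A. Enciso, D. Peralta-Salas, \emph{Approximation theorems for the Schr\"odinger equation and quantum vortex reconnection}, Comm. Math. Phys. 387 (2021), 1111--1149.

\bibitem{Gerard} P. G\'erard, \emph{The Cauchy problem for the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e C 23 (2006), 765--779.

\bibitem{Heinonen} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.

\bibitem{Jerrard} R. L. Jerrard, \emph{Vortex filament dynamics for Gross--Pitaevsky type equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002), 733--768.

\bibitem{JSeis} R. L. Jerrard, C. Seis, \emph{On the vortex filament conjecture for Euler flows}, Arch. Ration. Mech. Anal. 224 (2017), 135--172.

\bibitem{JSmaps} R. L. Jerrard, D. Smets, \emph{On Schr\"odinger maps from $T^1$ to $S^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 637--680.

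\bibitem{JS} R. L. Jerrard, D. Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015), 1487--1515.

\bibitem{JSleap} R. L. Jerrard, D. Smets, \emph{Leapfrogging vortex rings for the three dimensional Gross--Pitaevskii equation}, Ann. PDE 4 (2018).

\bibitem{JSpar} R. L. Jerrard, D. Smets, \emph{Dynamics of nearly parallel vortex filaments for the Gross--Pitaevskii equation}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{JSoner} R. L. Jerrard, H. M. Soner, \emph{The Jacobian and the Ginzburg--Landau energy}, Calc. Var. Partial Differential Equations 14 (2002), 151--191.

\bibitem{Kida} S. Kida, \emph{A vortex filament moving without change of form}, J. Fluid Mech. 112 (1981), 397--409.

\bibitem{KS} M. Kurzke, D. Spirn, \emph{Quantitative equipartition of the Ginzburg--Landau energy with applications}, Indiana Univ. Math. J. 59 (2010), 2077--2092.

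\bibitem{LX} F.-H. Lin, J. X. Xin, \emph{On the incompressible fluid limit and the vortex motion law of the nonlinear Schr\"odinger equation}, Comm. Math. Phys. 200 (1999), 249--274.

\bibitem{SS} E. Sandier, S. Serfaty, \emph{A product-estimate for Ginzburg--Landau and corollaries}, J. Funct. Anal. 211 (2004), 219--244.

\bibitem{Serfaty} S. Serfaty, \emph{Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations}, J. Amer. Math. Soc. 30 (2017), 713--768.

\end{thebibliography}

\end{document}
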